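\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{dfn}{Definition}[section]
\newtheorem{them}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{cla}[dfn]{Claim}
\newtheorem{Que}[dfn]{Question}
\newtheorem{Cor}[dfn]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[dfn]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\slk}{\mathrm{sl}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\ECH}{\mathrm{ECH}}
\newcommand{\EHZ}{\mathrm{EHZ}}
\newcommand{\std}{\mathrm{std}}

\begin{document}
\pagestyle{plain}

\title[]{Viterbo's conjecture for centrally symmetric convex bodies in $\mathbb{R}^{4}$ and the ECH spectrum of $L(2,1)$}
\author{Claude}
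\date{Autonomous unpublished manuscript}

\begin{abstract}
Viterbo conjectured that the ball has the largest symplectic capacity among convex bodies of a given volume. Haim-Kislev and Ostrover found a counterexample in $\R^{4}$, which is not centrally symmetric. We prove the conjecture for every centrally symmetric convex body in $\R^{4}$ and every normalized capacity. If the body is smooth and strictly convex, equality holds only for symplectic balls. The inequality follows from a sharp lower bound for the whole ECH spectrum of a strictly convex contact form on $L(2,1)$. To obtain it, we show that the cobordism map to a small ellipsoid detects the relevant classes only through periodic orbits of Conley-Zehnder index one, and we use convexity to determine the self-linking numbers of these orbits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
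We identify $\R^{2n}$ with $\C^{n}$ and write $\omega(a,b)=\langle ia,b\rangle$ and $\lambda_{0}=\frac12\omega(x,dx)$. A convex body is a compact convex set with non-empty interior. It is \emph{centrally symmetric} if $X=-X$. We call it \emph{strictly convex} if its boundary is smooth and has positive definite second fundamental form. If a strictly convex body $X$ contains $0$ in its interior, then $\lambda_{0}|_{\partial X}$ is a contact form. The least period of its Reeb orbits is the Ekeland-Hofer-Zehnder capacity $c_{\EHZ}(X)$. This function extends to all convex bodies by continuity in the Hausdorff metric.

\begin{dfn}
A normalized capacity is a function $c$ from the subsets of $\R^{2n}$ to $[0,\infty]$ which is monotone under inclusion, is invariant under the symplectomorphisms of $\R^{2n}$, satisfies $c(rX)=r^{2}c(X)$, and takes the value $1$ on both $\{\pi|z|^{2}\leq1\}$ and $\{\pi|z_{1}|^{2}\leq1\}$.
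\end{dfn}

Viterbo \cite{V} conjectured that
\begin{equation}\label{viterbo}
c(X)^{n}\leq n!\,\vol(X)
\end{equation}
for every convex body $X\subset\R^{2n}$ and every normalized capacity $c$. This is true if $c$ is multiplied by a positive constant independent of $n$ \cite{AMO}. For $c_{\EHZ}$ it is true near the ball. This was shown in $\R^{4}$ by means of global surfaces of section of disk type \cite{ABHS1}, and later in all dimensions \cite{AB}; see also \cite{Ed}. In $\R^{4}$ it is also true for monotone toric domains \cite{GHR}.

On the other hand, convexity cannot be weakened to dynamical convexity \cite{ABHS2}, and the conjecture itself is false.

\begin{them}[\cite{HKO}]\label{pentagon}
There is a Lagrangian product $X\subset\R^{4}$ of two regular pentagons with $c_{\EHZ}(X)^{2}>2\,\vol(X)$.
\end{them}

This example leaves the following question open.

\begin{Que}\label{question}
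Does \eqref{viterbo} hold for centrally symmetric convex bodies?
\end{Que}

The symmetric case is the one that matters in convex geometry: Artstein-Avidan, Karasev and Ostrover \cite{AKO} showed that \eqref{viterbo} for the product of a symmetric body and its polar is the symmetric Mahler inequality. Recently Chaidez and Tanny \cite{CT} studied \eqref{viterbo} in $\R^{4}$ in the presence of a finite group of symmetries, by relating it to Pu's inequality.

In $\R^{4}$, Question \ref{question} is a problem about a lens space. If $X$ is strictly convex and centrally symmetric, then $\lambda_{0}$ descends to a contact form $\lambda_{X}$ on $\partial X/\{\pm1\}$. By radial projection we regard $\lambda_{X}$ as a contact form for the standard contact structure $\xi_{\std}$ on $L(2,1)=S^{3}/\{\pm1\}$. Its volume is
\[
\Vol(L(2,1),\lambda_{X}):=\int_{L(2,1)}\lambda_{X}\wedge d\lambda_{X}=\vol(X).
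\]

Write $A(\gamma)$ for the period of an orbit $\gamma$ in $L(2,1)$. Write $\mu(\gamma)$ for its Conley-Zehnder index and, if $\gamma$ is simple, $\slk(\gamma)\in\frac12\Z$ for its rational self-linking number. Both are taken with respect to a global trivialization of $\xi_{\std}$. A contact form is \emph{dynamically convex} if $\mu(\gamma)\geq3$ for all contractible orbits. The form $\lambda_{X}$ has this property \cite{HWZ}.

Let $\mathcal{S}_{2}$ be the set of simple orbits which are isotopic to a projective line and have $\slk=-\frac12$. For a dynamically convex form, Hryniewicz and Salom\~ao \cite{HrS} proved that $\mathcal{S}_{2}$ is non-empty and that the double cover of each of its elements bounds a global surface of section of disk type. Shibata found that embedded contact homology (ECH) computes the least area of such a disk with boundary of index one.

\begin{them}[\cite{Sh}]\label{shibata}
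If $(L(2,1),\lambda)$ is strictly convex, or non-degenerate and dynamically convex, then
\[
c_{1}^{\ECH}(L(2,1),\lambda)=2\inf\{A(\gamma)\mid\gamma\in\mathcal{S}_{2},\ \mu(\gamma)=1\}.
\]
\end{them}

Thus the first term of the ECH spectrum is a period, while its asymptotic growth gives the volume \cite{CHR}. In this paper we connect the two ends of the spectrum, and thereby answer Question \ref{question} in $\R^{4}$.

\subsection{Main results}

\begin{them}\label{maintheorem}
Let $X\subset\R^{4}$ be a centrally symmetric convex body.
\begin{itemize}
\item[(A).] We have
\[
c_{\EHZ}(X)^{2}\leq2\,\vol(X),
\]
and the same inequality holds for every normalized capacity.
\item[(B).] If $X$ is strictly convex, then for every $k\geq1$,
\[
c_{k}^{\ECH}(L(2,1),\lambda_{X})\geq\lfloor\sqrt{k}\rfloor\,c_{\EHZ}(X).
\]
\item[(C).] If $X$ is strictly convex, then $c_{\EHZ}(X)^{2}=2\,\vol(X)$ if and only if $X$ is symplectomorphic to a closed ball.
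\end{itemize}
\end{them}

For the round ball, (B) is an equality for every $k$. We deduce Theorem \ref{maintheorem} from the next result, which needs only dynamical convexity.

\begin{them}\label{orbits}
Let $\lambda$ be a non-degenerate dynamically convex contact form for $(L(2,1),\xi_{\std})$, and let $d$ be a positive integer. Then there are simple orbits $\gamma_{1},\dots,\gamma_{N}$, not necessarily distinct, and positive integers $D_{1},\dots,D_{N}$ such that
\[
\mu(\gamma_{i})=1,\qquad\slk(\gamma_{i})=\tfrac12D_{i}^{2}-1,
\]
and
\[
\sum_{i=1}^{N}D_{i}=2d,\qquad\sum_{i=1}^{N}A(\gamma_{i})\leq c_{d^{2}}^{\ECH}(L(2,1),\lambda).
\]
\end{them}

We give two consequences of Theorem \ref{maintheorem}. For convex bodies $K,T\subset\R^{2}$, the capacity $c_{\EHZ}$ of the Lagrangian product $K\times T$ is the least length $\ell_{T}(K)$ of a closed Minkowski billiard trajectory in $K$, where length is measured by the support function of $T$ \cite{AO2}. Hence (A) is a sharp isoperimetric inequality for these billiards.

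\begin{Cor}
If $K,T\subset\R^{2}$ are centrally symmetric convex bodies, then
\[
\ell_{T}(K)^{2}\leq2\,\mathrm{area}(K)\,\mathrm{area}(T).
\]
\end{Cor}

When $T$ is the polar of $K$, we have $\ell_{T}(K)=4$ by \cite{AKO}, and this is Mahler's inequality in the plane. Without any symmetry we get an explicit constant.

\begin{Cor}\label{general}
Every convex body $X\subset\R^{4}$ satisfies $c_{\EHZ}(X)^{2}\leq\frac{35}{8}\cdot2\,\vol(X)$.
\end{Cor}

\begin{proof}[\bf Proof of Corollary \ref{general}]
The difference body $X-X$ is centrally symmetric. The Brunn-Minkowski inequality for $c_{\EHZ}^{1/2}$ \cite{AO1} gives $c_{\EHZ}(X-X)\geq4c_{\EHZ}(X)$. The Rogers-Shephard inequality \cite{RS} gives $\vol(X-X)\leq70\,\vol(X)$. Now apply (A) to $X-X$.
\end{proof}

\begin{rem}
\begin{itemize}
\item[(1).] By Theorem \ref{shibata} and Proposition \ref{selflinking} below, the proof of (B) also gives $c_{k}^{\ECH}\geq\lfloor\sqrt{k}\rfloor\,c_{1}^{\ECH}$, and hence $(c_{1}^{\ECH})^{2}\leq2\Vol$, for every strictly convex $(L(2,1),\lambda)$. Theorem \ref{shibata} is not used in the proof of Theorem \ref{maintheorem}.
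\item[(2).] We do not construct symplectic embeddings. In particular, we do not show that the Gromov width of $X$ equals $c_{\EHZ}(X)$. The method also says nothing about Question \ref{question} in higher dimensions.
\end{itemize}
\end{rem}

\subsection{Idea and outline of this paper}
Place a small and nearly round ellipsoid at the center of $X$, and divide by $\pm1$. Let $e$ be the shorter orbit on the quotient of its boundary. The ECH cobordism map gives a broken holomorphic current from an orbit set of action at most $c_{d^{2}}^{\ECH}$ to $e^{2d}$. In $L(2,1)$ the orbit $e$ has index $1$, whereas its lift to $S^{3}$ has index $3$. For this reason the negative ends at $e$ cause no loss in the adjunction formula. This forces every component of the current to have a single positive end, at an orbit of index one. The self-linking number of that orbit then determines the multiplicity of the negative ends.

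Multiple covers could spoil this count. We exclude this by first making the monodromy angles of the orbits of index one very close to $1$. The control of multiple covers by nearly integral angles is an idea of Hutchings \cite{H5}, and local changes of the flow near elliptic orbits appear in \cite{CGH}. The argument as a whole is modelled on the fact that, on a complex surface with positive anticanonical class, the ample cone is determined by rational curves of small anticanonical degree.

Convexity, as opposed to dynamical convexity, is needed only to show that an orbit of index one has $\slk=-\frac12$. For the shortest orbits of a strictly convex body, the corresponding statement is due to Abbondandolo, Edtmair and Kang \cite{AEK}, and a simpler proof in the symmetric case is given in \cite{CT}. We need it for orbits of arbitrarily large period, and we obtain it from the second variation of Clarke's dual action.

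Section 2 collects the known results that we use. Section 3 treats the orbits of index one. In Section 4 we study the holomorphic curves and prove Theorem \ref{orbits} for suitably modified contact forms. In Section 5 we construct the modification and complete the proofs.

\section{Preliminaries}
From now on $Y=L(2,1)$, and all contact forms on $Y$ are positive multiples of the standard one. Let $j(z_{1},z_{2})=(-\bar z_{2},\bar z_{1})$. Then
\begin{equation}\label{jx}
\langle x,jx\rangle=\omega(x,jx)=0\qquad(x\in\C^{2}).
\end{equation}
The frame $(jx,ijx)$ of the standard contact structure on $S^{3}$ descends to a trivialization $\tau$ of $\xi_{\std}$ on $Y$. All indices, winding numbers and writhes refer to $\tau$.

\subsection{Conley-Zehnder index}
For a periodic orbit $\gamma$, possibly degenerate, let $\theta(\gamma)\in\R$ be the rotation number of the linearized flow on $\xi_{\std}$, counted in full turns. It depends continuously on the linearized flow, and $\theta(\gamma^{k})=k\theta(\gamma)$. For a non-degenerate contact form there are two cases. If $\gamma$ is hyperbolic, then $\mu(\gamma)=2\theta(\gamma)$. If $\gamma$ is elliptic, then $\theta(\gamma)$ is its monodromy angle, which is irrational, and $\mu(\gamma)=2\lfloor\theta(\gamma)\rfloor+1$. In both cases
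\begin{equation}\label{mutheta}
\mu(\gamma)>2\theta(\gamma)-1.
\end{equation}

The next lemma is essentially \cite[Lemma 3.1]{Sh}.

\begin{lem}\label{indexone}
Let $(Y,\lambda)$ be non-degenerate and dynamically convex. Then every orbit has $\theta>\frac12$. An orbit $\gamma$ has $\theta(\gamma)<1$ if and only if $\mu(\gamma)=1$. In that case $\gamma$ is simple, elliptic and non-contractible, and $\mu(\gamma^{2})=3$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{indexone}]
A contractible orbit has $\mu\geq3$, and hence $\theta>1$. Since $\gamma^{2}$ is contractible, we get $\theta(\gamma)>\frac12$. Therefore multiply covered orbits also have $\theta>1$. The remaining statements follow from the two formulas for $\mu$.
\end{proof}

Let $X\subset\R^{4}$ be strictly convex with $0$ in its interior. Let $H$ be the function which is positively homogeneous of degree two and equal to $1$ on $\partial X$. The Reeb flow is given by $\dot x=i\nabla H(x)$, and $\omega(x,\dot x)=2$. Let $x$ be an orbit of period $P$. Its Hessian $S(t)=\nabla^{2}H(x(t))$ is positive definite. The second variation of the dual action is
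\[
\mathcal{B}(v)=\int_{0}^{P}\bigl(\langle S^{-1}i\dot v,i\dot v\rangle-\omega(v,\dot v)\bigr)dt,\qquad v\in W^{1,2}(\R/P\Z,\R^{4}).
\]

\begin{prp}[{\cite[Chapter I]{Ek}, \cite[Chapter 15]{Lo}}]\label{ekeland}
The Morse index of $\mathcal{B}$ is $\mu(x)-3$.
\end{prp}

To check the normalization, recall that this Morse index is $\mu_{CZ}(\Phi)-2$. Here $\Phi$ is the fundamental solution of $\dot v=iSv$ on $[0,P]$, and $\mu_{CZ}$ is the lower semi-continuous Conley-Zehnder index. Both $x$ and $\dot x$ solve this equation. So in the frame formed by $x$, $\dot x$ and $\tau$, which is defined on all of $\partial X$, the path $\Phi$ is the sum of a constant path, of index $-1$, and a path of index $\mu(x)$.

\subsection{ECH on $L(2,1)$}
We refer to \cite{H4} for the construction of ECH, and we use $\Z/2$ coefficients. An orbit set is a formal product $\alpha=\prod\gamma^{n_{\gamma}}$ of finitely many simple orbits with non-negative multiplicities. Its action is $A(\alpha)=\sum n_{\gamma}A(\gamma)$.

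The linking number $\lk$ of two disjoint knots in $Y$ is half of the linking number of their preimages in $S^{3}$. The number $\slk(\gamma)$ is the linking number of $\gamma$ with its push-off along $\tau$. For orbit sets $\alpha=\prod\gamma^{n_{\gamma}}$ and $\alpha'=\prod\gamma^{n'_{\gamma}}$, put
\[
Q_{\tau}(\alpha,\alpha')=\sum_{\gamma}n_{\gamma}n'_{\gamma}\,\slk(\gamma)+\sum_{\gamma\neq\eta}n_{\gamma}n'_{\eta}\,\lk(\gamma,\eta).
\]
We have $H_{2}(Y)=0$, and all relative first Chern numbers vanish because $\tau$ is global. So the ECH index of a null-homologous orbit set relative to $\emptyset$ is
\begin{equation}\label{echindex}
I(\alpha)=Q_{\tau}(\alpha,\alpha)+\sum_{\gamma}\sum_{k=1}^{n_{\gamma}}\mu(\gamma^{k}).
\end{equation}

The group $\ECH(Y,\xi_{\std},0)$ has a basis $\{\zeta_{k}\}_{k\geq0}$, where $\zeta_{k}$ has degree $2k$, $\zeta_{0}=[\emptyset]$ and $U\zeta_{k+1}=\zeta_{k}$; see \cite[\S2.2]{Sh}. For non-degenerate $\lambda$, the number $c_{k}^{\ECH}(Y,\lambda)$ is the least $L$ such that $\zeta_{k}$ is represented by a sum of generators of action at most $L$. It extends to all contact forms, and $f\mapsto c_{k}^{\ECH}(Y,f\lambda)$ is $C^{0}$-continuous \cite{H3}.

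\begin{them}[\cite{CHR}]\label{weyl}
$\displaystyle\lim_{k\to\infty}c_{k}^{\ECH}(Y,\lambda)^{2}/k=2\Vol(Y,\lambda)$.
\end{them}

\subsection{Cobordisms and $J$-holomorphic curves}\label{cobordisms}
Let $\lambda_{+}$ and $\lambda_{-}=f\lambda_{+}$ be non-degenerate, with $0<f<1$. The region between them in the symplectization is an exact cobordism. On its completion we fix a cobordism-compatible almost complex structure $J$ whose restrictions to the two ends are generic. The cobordism map on ECH sends $\zeta_{k}$ to $\zeta_{k}$ \cite{H3}. By \cite[Theorem 1.9]{HT}, it is induced by a chain map whose coefficient from $\alpha$ to $\beta$ vanishes unless there is a broken $J$-holomorphic current from $\alpha$ to $\beta$. The levels of such a current in the symplectizations have non-negative ECH index \cite[Proposition 3.7]{H4}, and no level increases the action. We use these facts in the following form.

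\begin{prp}\label{existence}
Suppose that the ECH differential of $\lambda_{-}$ vanishes. Let $\beta_{0}$ be a null-homologous ECH generator of $\lambda_{-}$ with $I(\beta_{0})=2k$. Then there is a $J$-holomorphic current in the completed cobordism from a null-homologous orbit set $\alpha$ of $\lambda_{+}$ to an orbit set $\beta$ of $\lambda_{-}$ such that
\[
I(\alpha)\leq2k,\qquad A(\beta_{0})\leq A(\beta)\leq A(\alpha)\leq c_{k}^{\ECH}(Y,\lambda_{+}).
\]
\end{prp}

A current is a finite sum $\sum d_{i}C_{i}$, where the $C_{i}$ are distinct irreducible somewhere injective curves and the $d_{i}$ are positive integers. By exactness, every $C_{i}$ has a positive end.

Let $C$ be such a curve from $\alpha$ to $\beta$. Its ends define braids around the orbits of $\alpha$ and $\beta$. Let $w_{+}(C)$ and $w_{-}(C)$ be the total writhes of the braids at the positive and at the negative ends. The relative adjunction formula \cite{H1,H2} reads
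\begin{equation}\label{adjunction}
Q_{\tau}(\alpha,\alpha)+w_{+}(C)=Q_{\tau}(\beta,\beta)+w_{-}(C)-\chi(C)+2\delta(C),
\end{equation}
where $\delta(C)\geq0$ counts the singular points. Let $C'\neq C$ be another such curve, from $\alpha'$ to $\beta'$. Let $\ell_{\pm}(C,C')$ be the total linking numbers of the braids of $C$ and $C'$ around their common orbits. Positivity of intersections gives
\begin{equation}\label{positivity}
Q_{\tau}(\alpha,\alpha')+\ell_{+}(C,C')\geq Q_{\tau}(\beta,\beta')+\ell_{-}(C,C').
\end{equation}

The writhe of a braid with components $b_{i}$ is $\sum_{i}w(b_{i})+\sum_{i\neq l}\ell(b_{i},b_{l})$. Its terms are estimated as follows.

\begin{prp}[{\cite[\S6]{H1}, \cite[\S5.1]{H4}, \cite{Si1}}]\label{braids}
Let $b$ and $b'$ be the braids of two distinct ends, of multiplicities $m$ and $m'$, at the same simple orbit $\gamma$. Put $\theta=\theta(\gamma)$.
\begin{itemize}
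\item[(1).] For positive ends, $w(b)\leq(m-1)\lfloor m\theta\rfloor$ and $\ell(b,b')\leq\max(m\lfloor m'\theta\rfloor,m'\lfloor m\theta\rfloor)$.
\item[(2).] For negative ends, $\ell(b,b')\geq\min(m\lceil m'\theta\rceil,m'\lceil m\theta\rceil)$.
\item[(3).] Write a negative end as the graph of a section $V(s,t)$ of $\xi_{\std}$ along $\gamma^{m}$, with $t\in\R/m\Z$. Then for $1\leq l<m$,
\[
V(s,t)-V(s,t+l)=e^{\nu_{l}s}\bigl(\eta_{l}(t)+o(1)\bigr)\qquad(s\to-\infty),
\]
where $\eta_{l}$ is an eigenfunction of the asymptotic operator of $\gamma^{m}$ with winding number $\mathrm{wind}(\eta_{l})\geq\lceil m\theta\rceil$. Moreover $w(b)=\sum_{l}\mathrm{wind}(\eta_{l})$.
\end{itemize}
\end{prp}

We also recall that, for each integer, the eigenfunctions of an asymptotic operator with that winding number span a space of dimension two \cite{HWZ}.

\section{Orbits of index one in strictly convex $L(2,1)$}

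\begin{prp}\label{selflinking}
Let $X\subset\R^{4}$ be strictly convex and centrally symmetric, and assume that $\lambda_{X}$ is non-degenerate. If $\mu(\gamma)=1$, then $\gamma\in\mathcal{S}_{2}$. In particular, $\slk(\gamma)=-\frac12$.
\end{prp}

Put $T=A(\gamma)$. By Lemma \ref{indexone}, $\gamma$ lifts to an orbit $x$ on $\partial X$ with $x(t+T)=-x(t)$, and this orbit of period $2T$ has index $3$. By Proposition \ref{ekeland}, its form $\mathcal{B}$ is non-negative.

\begin{lem}\label{halfturn}
We have $\omega(x(s),x(t))>0$ whenever $0<t-s<T$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{halfturn}]
We may assume that $s=0$. Fix $u\in(0,T)$ and put $g=\omega(x(0),x(u))$. Let $f$ be the $T$-periodic function which equals $p=1-u/T$ on $(0,u)$ and $q=-u/T$ on $(u,T)$. Its mean value is zero, so there is a $T$-periodic Lipschitz function $\varphi$ with $\dot\varphi=-f$. Define
\[
y(t)=\begin{cases}p\,x(t)-\frac12\bigl(x(u)+x(0)\bigr)&(0\leq t\leq u),\\[2pt]
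q\,x(t)+\frac12\bigl(x(u)-x(0)\bigr)&(u\leq t\leq T).\end{cases}
\]
Since $p-q=1$, the two expressions agree at $t=u$, and $y(T)=-y(0)$. Extend $y$ by $y(t+T)=-y(t)$. Then $y$ is a Lipschitz loop of period $2T$ with $\dot y=f\dot x$. Using $\omega(x,\dot x)=2$ and $x(T)=-x(0)$, we compute
\begin{equation}\label{areay}
\int_{0}^{T}\omega(y,\dot y)\,dt=2\int_{0}^{T}f^{2}dt-pg+qg=2\int_{0}^{T}f^{2}dt-g.
\end{equation}

We evaluate $\mathcal{B}$ on $v=y+\varphi\dot x$. We have $\dot v=\varphi\ddot x=\varphi\,iS\dot x$, so
\[
\langle S^{-1}i\dot v,i\dot v\rangle=\varphi^{2}\langle S\dot x,\dot x\rangle=\varphi^{2}\omega(\dot x,\ddot x).
\]
The bilinear form $\int\omega(a,\dot b)\,dt$ is symmetric on loops, and $\omega(\varphi\dot x,\dot y)=0$. Hence
\[
\int_{0}^{2T}\omega(v,\dot v)\,dt=\int_{0}^{2T}\omega(y,\dot y)\,dt+\int_{0}^{2T}\varphi^{2}\omega(\dot x,\ddot x)\,dt.
\]
Together with \eqref{areay}, this gives
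\[
0\leq\mathcal{B}(v)=-\int_{0}^{2T}\omega(y,\dot y)\,dt=2g-4\int_{0}^{T}f^{2}dt.
\]
Therefore $g>0$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{selflinking}]
Let $\mathcal{P}$ be the set of continuous curves $z:\R\to\R^{4}$ such that $z(t+T)=-z(t)$ and
\begin{equation}\label{classP}
\omega(z(s),z(t))>0\qquad(0<t-s<T).
\end{equation}
By antiperiodicity, it is enough to require \eqref{classP} for $0\leq s<t<T$. Lemma \ref{halfturn} says that $x\in\mathcal{P}$.

For $z\in\mathcal{P}$, the radial projection of $z$ is a simple closed curve $K_{z}\subset S^{3}$. Let $K_{z}^{\phi}$ be its image under $\cos\phi+j\sin\phi$, where $0<\phi<\pi$. We claim that these two curves are disjoint. Suppose that $z(t)$ is a multiple of $(\cos\phi+j\sin\phi)z(s)$. Then $\omega(z(s),z(t))=0$ by \eqref{jx}. So $z(t)=\pm z(s)$ by \eqref{classP}, which is impossible because $jz(s)$ is orthogonal to $z(s)$.

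Thus the linking number of $K_{z}$ and $K_{z}^{\phi}$ is independent of $\phi$ and constant along paths in $\mathcal{P}$. For $z=x$ it equals $2\,\slk(\gamma)$.

Let $z\in\mathcal{P}$ and $0<u<T$. Replace $z|_{[0,u]}$ by the affinely parametrized segment from $z(0)$ to $z(u)$, and extend antiperiodically. The new curve is in $\mathcal{P}$. Indeed, for $0\leq s<t\leq u$ the left side of \eqref{classP} is a positive multiple of $\omega(z(0),z(u))$. For $s\leq u<t<T$ it is a convex combination of $\omega(z(0),z(t))$ and $\omega(z(u),z(t))$.

We apply this to $x$ and let $u$ increase from $0$ to $T/2$. Then we do the same starting at time $T/2$. This joins $x$ in $\mathcal{P}$ to the parallelogram with vertices $\pm x(0)$ and $\pm x(T/2)$. It spans a symplectic plane, which can be moved to a complex line by a path of linear symplectic maps. These maps preserve $\mathcal{P}$. At the end $K_{z}$ is a Hopf fiber, whose self-linking number is $-1$. Hence $\slk(\gamma)=-\frac12$.

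Finally, the curves of this path are uniformly Lipschitz, and $\omega(z,\dot z)$ is bounded below on them by a positive constant. So convolution in $t$ with a narrow mollifier turns the path into a smooth isotopy of antipodally symmetric transverse knots. Therefore $\gamma$ is isotopic to a projective line.
\end{proof}

\section{Behaviors of $J$-holomorphic curves for adapted contact forms}

\begin{dfn}
Let $L>0$. A non-degenerate contact form $\lambda$ on $Y$ is $L$-adapted if every simple orbit $\gamma$ with $A(\gamma)\leq L$ satisfies
\[
\theta(\gamma)>1-A(\gamma)/L\quad\text{and}\quad\theta(\gamma)>\tfrac12.
\]
\end{dfn}

In this section we prove the following.

\begin{prp}\label{adaptedcase}
The conclusion of Theorem \ref{orbits} holds for every $L$-adapted form $\lambda$ with $c_{d^{2}}^{\ECH}(Y,\lambda)\leq L$.
\end{prp}

Fix such $\lambda$, $d$ and $L$. All orbit sets in this section have action at most $L$.

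\subsection{A lower bound for the ECH index}
For a simple orbit $\gamma$ of $\lambda$, put $\hat\theta(\gamma)=\max(\theta(\gamma),1)$. For orbit sets of $\lambda$, define
\[
\widehat Q(\alpha,\alpha')=Q_{\tau}(\alpha,\alpha')+\sum_{\gamma}n_{\gamma}n'_{\gamma}\hat\theta(\gamma),\qquad\hat\theta(\alpha)=\sum_{\gamma}n_{\gamma}\hat\theta(\gamma).
\]
The form $\widehat Q$ is symmetric and bilinear in the multiplicities.

\begin{lem}\label{indexbound}
For a null-homologous orbit set $\alpha$ we have $I(\alpha)\geq\widehat Q(\alpha,\alpha)$. If equality holds, then every simple orbit which occurs in $\alpha$ has index one.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{indexbound}]
Suppose that $\gamma$ occurs in $\alpha$ with multiplicity $n\geq1$, and put $\theta=\theta(\gamma)$. If $\theta<1$, then $n(1-\theta)<nA(\gamma)/L\leq1$. So $\mu(\gamma^{k})=2k-1$ for $1\leq k\leq n$, and
\[
\sum_{k=1}^{n}\mu(\gamma^{k})=n^{2}=n^{2}\hat\theta(\gamma).
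\]
If $\theta\geq1$, then \eqref{mutheta} gives
\[
\sum_{k=1}^{n}\mu(\gamma^{k})>n^{2}\theta+n(\theta-1)\geq n^{2}\hat\theta(\gamma).
\]
Now use \eqref{echindex}.
\end{proof}

\subsection{The cobordism to a small ellipsoid}
For $r>0$ and irrational $\epsilon\in(0,1)$, let $\lambda_{-}$ be the contact form on $Y$ defined by the ellipsoid
\[
\pi|z_{1}|^{2}+\frac{\pi|z_{2}|^{2}}{1+\epsilon}\leq r.
\]
It has two simple orbits $e$ and $e'$. Both are elliptic, so its ECH differential vanishes. They satisfy
\begin{gather*}
A(e)=\frac r2,\qquad A(e')=\frac{r(1+\epsilon)}2,\qquad\theta(e)=1-\frac{\epsilon}{2(1+\epsilon)},\qquad\theta(e')=1+\frac\epsilon2,\\
\slk(e)=\slk(e')=-\tfrac12,\qquad\lk(e,e')=\tfrac12.
\end{gather*}
First choose $r$ so small that $\lambda_{-}<\lambda$ for every $\epsilon\in(0,1)$. Then choose $\epsilon$ with $2L\epsilon<r$ and $2d\epsilon<1$. For $m\leq\max(2L/r,2d)$ we have
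\begin{equation}\label{ceil}
\lceil m\theta(e)\rceil=m,\qquad\lceil m\theta(e')\rceil=m+1.
\end{equation}
In particular, \eqref{echindex} gives
\begin{equation}\label{bottomindex}
I(e^{2d})=-\tfrac12(2d)^{2}+\sum_{k=1}^{2d}(2k-1)=2d^{2}.
\end{equation}

For an orbit set $\beta=e^{m}(e')^{m'}$, put $D(\beta)=m+m'$. We consider curves in the cobordism from $\lambda_{+}=\lambda$ to $\lambda_{-}$ as in Subsection \ref{cobordisms}.

\begin{lem}\label{negativewrithe}
The braid $b$ of a negative end of multiplicity $m$ of a somewhere injective curve satisfies $w(b)\geq m^{2}-1$.
\end{lem}

This is a case of the sharp writhe bound of Siefring \cite{Si2}. We include the short argument.

\begin{proof}[\bf Proof of Lemma \ref{negativewrithe}]
By Proposition \ref{braids} (3), it suffices to show that $\mathrm{wind}(\eta_{l})\geq m+1$ for $1\leq l<m$. For an end at $e'$ this follows from \eqref{ceil}. For an end at $e$ we have to exclude $\mathrm{wind}(\eta_{l})=m$.

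The eigenfunctions of $e$ with winding number one pull back to eigenfunctions of $e^{m}$ with winding number $m$. By counting dimensions, these span all eigenfunctions with that winding number. So $\mathrm{wind}(\eta_{l})=m$ would imply that $\eta_{l}$ is $1$-periodic. Now add the formulas of Proposition \ref{braids} (3) at the times $t,t+l,\dots,t+(m-1)l$. The left side telescopes to zero, and the right side is $e^{\nu_{l}s}(m\eta_{l}(t)+o(1))$. This is a contradiction.
\end{proof}

\begin{lem}\label{curves}
Let $C$ be an irreducible somewhere injective curve from $\alpha$ to $\beta$.
\begin{itemize}
\item[(1).] We have $\widehat Q(\alpha,\alpha)\geq\frac12D(\beta)^{2}$. If equality holds, then $\alpha$ is a single orbit with multiplicity one.
\item[(2).] If $C'\neq C$ is another such curve, from $\alpha'$ to $\beta'$, then $\widehat Q(\alpha,\alpha')\geq\frac12D(\beta)D(\beta')$.
\end{itemize}
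\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{curves}]
(1). Let $N_{+}$ and $N_{-}$ be the numbers of positive and negative ends of $C$. By Proposition \ref{braids} (1), the positive ends at an orbit $\gamma$ contribute at most $(n_{\gamma}^{2}-n_{\gamma})\hat\theta(\gamma)$ to $w_{+}(C)$. Hence
\[
Q_{\tau}(\alpha,\alpha)+w_{+}(C)\leq\widehat Q(\alpha,\alpha)-\hat\theta(\alpha).
\]
Write $\beta=e^{m}(e')^{m'}$. By Proposition \ref{braids} (2) and \eqref{ceil}, the linking number of two negative ends at the same orbit is at least the product of their multiplicities. With Lemma \ref{negativewrithe}, this gives $w_{-}(C)\geq m^{2}+m'^{2}-N_{-}$. Since $Q_{\tau}(\beta,\beta)=-\frac12m^{2}-\frac12m'^{2}+mm'$, we obtain
\[
Q_{\tau}(\beta,\beta)+w_{-}(C)\geq\tfrac12D(\beta)^{2}-N_{-}.
\]
Finally, $-\chi(C)\geq N_{+}+N_{-}-2$. When we substitute these three inequalities in \eqref{adjunction}, the number $N_{-}$ cancels, and we get
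\[
\widehat Q(\alpha,\alpha)-\tfrac12D(\beta)^{2}\geq\hat\theta(\alpha)+N_{+}-2.
\]
Here $\hat\theta(\alpha)\geq\sum n_{\gamma}\geq N_{+}\geq1$. So the right side is non-negative, and it vanishes only if $\sum n_{\gamma}=1$.

(2). Write $\beta'=e^{n}(e')^{n'}$. The same bounds for the linking numbers give
\[
Q_{\tau}(\alpha,\alpha')+\ell_{+}(C,C')\leq\widehat Q(\alpha,\alpha')
\]
and
\[
Q_{\tau}(\beta,\beta')+\ell_{-}(C,C')\geq Q_{\tau}(\beta,\beta')+mn+m'n'=\tfrac12(m+m')(n+n').
\]
Now apply \eqref{positivity}.
\end{proof}

\subsection{Proof of Proposition \ref{adaptedcase}}
\begin{proof}
By \eqref{bottomindex}, we can apply Proposition \ref{existence} with $\beta_{0}=e^{2d}$ and $k=d^{2}$. We obtain a current $\sum d_{i}C_{i}$ from $\alpha$ to $\beta$ with
\[
I(\alpha)\leq2d^{2},\qquad A(e^{2d})\leq A(\beta)\leq A(\alpha)\leq c_{d^{2}}^{\ECH}(Y,\lambda)\leq L.
\]
The first inequality for the actions implies $(1+\epsilon)D(\beta)\geq2d$. Since $2d\epsilon<1$, it follows that $D(\beta)\geq2d$.

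Let $C_{i}$ go from $\alpha_{i}$ to $\beta_{i}$, and put $D_{i}=D(\beta_{i})$. Then $\alpha=\prod\alpha_{i}^{d_{i}}$ and $D(\beta)=\sum d_{i}D_{i}$. Lemma \ref{indexbound} and Lemma \ref{curves} give
\begin{align*}
2d^{2}\geq I(\alpha)\geq\widehat Q(\alpha,\alpha)&=\sum_{i,l}d_{i}d_{l}\,\widehat Q(\alpha_{i},\alpha_{l})\\
&\geq\frac12\sum_{i,l}d_{i}d_{l}D_{i}D_{l}=\frac12D(\beta)^{2}\geq2d^{2}.
\end{align*}
So all of these inequalities are equalities. In particular $\sum d_{i}D_{i}=2d$. By the equality cases of the two lemmas, each $\alpha_{i}$ is a single simple orbit $\gamma_{i}$ of index one, with multiplicity one, and
\[
\slk(\gamma_{i})+1=\widehat Q(\alpha_{i},\alpha_{i})=\tfrac12D_{i}^{2}.
\]
Moreover $\sum d_{i}A(\gamma_{i})=A(\alpha)\leq c_{d^{2}}^{\ECH}(Y,\lambda)$. To obtain the required list, we discard the $\gamma_{i}$ with $D_{i}=0$ and repeat each of the others $d_{i}$ times.
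\end{proof}

\section{Proofs of the main results}

\subsection{Construction of adapted contact forms}

\begin{prp}\label{modification}
Let $(Y,\lambda)$ be non-degenerate and dynamically convex, and let $L,\sigma>0$. Then there is an $L$-adapted form $\lambda'=f\lambda$ with $|f-1|<\sigma$ and with the following property. For every simple orbit $\gamma'$ of $\lambda'$ with index one and $A(\gamma')\leq L$, there is an orbit $\gamma$ of $\lambda$ with index one such that
\[
\slk(\gamma)=\slk(\gamma'),\qquad|A(\gamma)-A(\gamma')|<\sigma.
\]
\end{prp}

\begin{proof}[\bf Proof of Proposition \ref{modification}]
Let $\Gamma$ be the finite set of orbits of $\lambda$ with index one and action at most $L$. By Lemma \ref{indexone}, they are simple and have $\frac12<\theta<1$. All other orbits of action at most $L$ have $\theta\geq1$.

Let $\gamma\in\Gamma$ and $T=A(\gamma)$. Choose coordinates $(t,v)\in\R/T\Z\times\C$ near $\gamma=\{v=0\}$ such that, along $\gamma$, the Reeb vector field $R$ is $\partial_{t}$ and the second factor is $\xi_{\std}$ with a symplectic trivialization in the class of $\tau$. The linearized flow is $\dot v=iM(t)v$ for a loop $M$ of symmetric real $2\times2$ matrices. Let $\theta_{c}$ be the rotation number over $[0,T]$ of
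\begin{equation}\label{linear}
\dot v=i(M(t)+c)v.
\end{equation}
It is continuous and non-decreasing in $c$, and it tends to infinity with $c$. So we can choose $\kappa\geq0$ with $1-T/L<\theta_{\kappa}<1$. Then
\begin{equation}\label{range}
\tfrac12<\theta_{c}<1\qquad(0\leq c\leq\kappa).
\end{equation}

Take a smooth function $\chi:\R\to[0,1]$ which equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. For $\varrho>0$ put $\chi_{n}(\varrho)=\chi(n^{-1}\log\varrho)$. Then
\begin{equation}\label{cutoff}
|\varrho\chi_{n}'(\varrho)|+|\varrho^{2}\chi_{n}''(\varrho)|=O(1/n).
\end{equation}
For large $n$, define $f_{n}=\exp(-\frac12\kappa\chi_{n}(|v|)|v|^{2})$ near each $\gamma\in\Gamma$, with its own constant $\kappa$, and $f_{n}=1$ elsewhere. Then $f_{n}\to1$ uniformly.

The Reeb vector field of $f_{n}\lambda$ is $f_{n}^{-1}(R+Z_{n})$, where $Z_{n}\in\xi_{\std}$ is defined by $d\lambda(Z_{n},\cdot)=d\log f_{n}$ on $\xi_{\std}$. By \eqref{cutoff}, near $\gamma$ it has the form
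\begin{equation}\label{field}
\partial_{t}+i\bigl(M(t)+\kappa\chi_{n}(|v|)\bigr)v\,\partial_{v}+E_{n},
\end{equation}
where $E_{n}$ vanishes on $\gamma$ and its first derivatives are $O(|v|+1/n)$. In particular, $\gamma$ is an orbit of $f_{n}\lambda$ with period $T$ and rotation number $\theta_{\kappa}$. Its multiple covers have $\theta>1$.

\begin{cla}\label{neworbits}
For large $n$, every orbit of $f_{n}\lambda$ of action at most $L$ which meets $\mathrm{supp}(f_{n}-1)$, and is not a cover of an element of $\Gamma$, has $\theta>1$.
\end{cla}

\begin{proof}[\bf Proof of Claim \ref{neworbits}]
Suppose not. After passing to a subsequence, there are such orbits $\eta_{n}$ with $\theta(\eta_{n})\leq1$ which meet the tube $\{|v|\leq e^{-n}\}$ around a fixed $\gamma\in\Gamma$. The vector fields \eqref{field} are uniformly Lipschitz and tangent to $\gamma$. By Gronwall's inequality, $|v|$ varies along $\eta_{n}$ by a factor which is bounded independently of $n$. So $\eta_{n}$ lies in a tube of radius $O(e^{-n})$, and the oscillation of $\chi_{n}(|v|)$ along $\eta_{n}$ is $O(1/n)$.

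Pass to a further subsequence so that $\eta_{n}$ goes $m$ times around the tube and $\kappa\chi_{n}(|v|)$ converges along $\eta_{n}$ to a constant $c\in[0,\kappa]$. Divide the $v$-component of $\eta_{n}$ by its initial norm. A subsequence converges to a non-zero $mT$-periodic solution of \eqref{linear}. Therefore $m\theta_{c}$ is an integer. By \eqref{range}, this forces $m\geq3$ and $m\theta_{c}\geq2$.

By \eqref{cutoff} and \eqref{field}, the linearized flow along $\eta_{n}$ also converges to the flow of \eqref{linear} on $[0,mT]$. Hence $\theta(\eta_{n})\to m\theta_{c}\geq2$, which is a contradiction.
\end{proof}

Fix a large $n$. Every orbit of $f_{n}\lambda$ of action at most $L$ is of one of three kinds: it has $\theta>1$; it is hyperbolic with $\theta=1$; or it belongs to $\Gamma$ and has rotation number $\theta_{\kappa}$.

Let $\lambda'$ be a non-degenerate form which is $C^{\infty}$-close to $f_{n}\lambda$. By the Arzel\`a-Ascoli theorem, each orbit of $\lambda'$ of action at most $L$ is $C^{\infty}$-close to one of these orbits. In the first two cases it has $\theta\geq1$. In the third case it is transversely isotopic to an element of $\Gamma$, and its period and rotation number are close to $T$ and $\theta_{\kappa}$. So $\lambda'$ has the required properties.
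\end{proof}

\subsection{Proof of Theorem \ref{orbits}}
\begin{proof}
Put $L=2c_{d^{2}}^{\ECH}(Y,\lambda)$. Apply Proposition \ref{modification} along a sequence $\sigma\to0$. The resulting forms $\lambda'$ satisfy $c_{d^{2}}^{\ECH}(Y,\lambda')\to c_{d^{2}}^{\ECH}(Y,\lambda)$. So Proposition \ref{adaptedcase} applies to them for small $\sigma$. It gives a list of at most $2d$ orbits of $\lambda'$. We replace each by the corresponding orbit of $\lambda$. The new list has all of the required properties, except that its total action is only bounded by $c_{d^{2}}^{\ECH}(Y,\lambda')+2d\sigma$.

Since $\lambda$ is non-degenerate, there are only finitely many such lists. One of them occurs for arbitrarily small $\sigma$, and it has total action at most $c_{d^{2}}^{\ECH}(Y,\lambda)$.
\end{proof}

\subsection{Proof of Theorem \ref{maintheorem}}
\begin{proof}[\bf Proof of Theorem \ref{maintheorem} (B)]
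Assume first that $\lambda_{X}$ is non-degenerate. Apply Theorem \ref{orbits} with $d=\lfloor\sqrt{k}\rfloor$. Proposition \ref{selflinking} gives $\slk(\gamma_{i})=-\frac12$. So $D_{i}=1$ for all $i$, and $N=2d$. Each $\gamma_{i}^{2}$ lifts to a periodic orbit on $\partial X$, and hence $2A(\gamma_{i})\geq c_{\EHZ}(X)$. Therefore
\[
c_{k}^{\ECH}(Y,\lambda_{X})\geq c_{d^{2}}^{\ECH}(Y,\lambda_{X})\geq\sum_{i=1}^{2d}A(\gamma_{i})\geq d\,c_{\EHZ}(X).
\]
In general, $\lambda_{X}$ is a $C^{\infty}$-limit of non-degenerate forms on $Y$. These eventually come from strictly convex centrally symmetric bodies. Both sides of the inequality pass to the limit.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{maintheorem} (A)]
If $X$ is strictly convex, then (B) and Theorem \ref{weyl} give
\[
c_{\EHZ}(X)^{2}\leq\lim_{d\to\infty}\frac{c_{d^{2}}^{\ECH}(Y,\lambda_{X})^{2}}{d^{2}}=2\Vol(Y,\lambda_{X})=2\,\vol(X).
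\]
Every centrally symmetric convex body is a Hausdorff limit of strictly convex centrally symmetric bodies, and both $c_{\EHZ}$ and $\vol$ are continuous. This proves the first statement. The second follows because every normalized capacity of a convex body in $\R^{4}$ is at most $c_{\EHZ}$ \cite[Corollary 1]{AEK}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{maintheorem} (C)]
Equality clearly holds for a symplectic ball. Conversely, assume that equality holds. Let $Z\subset\partial X$ be the union of the orbits of period $c_{\EHZ}(X)$. It is closed and centrally symmetric.

Suppose that $Z\neq\partial X$. Push $\partial X$ slightly inward on a symmetric compact set disjoint from $Z$. This gives strictly convex centrally symmetric bodies $X_{n}$ with $\vol(X_{n})<\vol(X)$ and $X_{n}\to X$ in $C^{\infty}$. By (A), $\partial X_{n}$ has an orbit of period less than $c_{\EHZ}(X)$. A subsequence of these orbits converges to an orbit in $Z$. So for large $n$ they avoid the perturbed region and are orbits on $\partial X$. This contradicts the definition of $c_{\EHZ}(X)$.

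Thus all orbits on $\partial X$ are periodic with the same minimal period. A smooth star-shaped domain in $\R^{4}$ with this property is symplectomorphic to a closed ball \cite[Proposition 4.3]{ABHS1}.
\end{proof}

\begin{thebibliography}{ABHS2}
\bibitem[AB]{AB} A. Abbondandolo and G. Benedetti, On the local systolic optimality of Zoll contact forms, Geom. Funct. Anal. 33 (2023), 299--363.
\bibitem[ABHS1]{ABHS1} A. Abbondandolo, B. Bramham, U. L. Hryniewicz and P. A. S. Salom\~ao, Sharp systolic inequalities for Reeb flows on the three-sphere, Invent. Math. 211 (2018), 687--778.
\bibitem[ABHS2]{ABHS2} A. Abbondandolo, B. Bramham, U. L. Hryniewicz and P. A. S. Salom\~ao, Systolic ratio, index of closed orbits and convexity for tight contact forms on the three-sphere, Compos. Math. 154 (2018), 2643--2680.
\bibitem[AEK]{AEK} A. Abbondandolo, O. Edtmair and J. Kang, On closed characteristics of minimal action on a convex three-sphere, arXiv:2412.01777.
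\bibitem[AKO]{AKO} S. Artstein-Avidan, R. Karasev and Y. Ostrover, From symplectic measurements to the Mahler conjecture, Duke Math. J. 163 (2014), 2003--2022.
\bibitem[AMO]{AMO} S. Artstein-Avidan, V. Milman and Y. Ostrover, The M-ellipsoid, symplectic capacities and volume, Comment. Math. Helv. 83 (2008), 359--369.
\bibitem[AO1]{AO1} S. Artstein-Avidan and Y. Ostrover, A Brunn-Minkowski inequality for symplectic capacities of convex domains, Int. Math. Res. Not. (2008), rnn044.
\bibitem[AO2]{AO2} S. Artstein-Avidan and Y. Ostrover, Bounds for Minkowski billiard trajectories in convex bodies, Int. Math. Res. Not. (2014), 165--193.
\bibitem[CT]{CT} J. Chaidez and S. Tanny, The Pu inequality and the Viterbo conjecture with finite symmetry, arXiv:2610.31906.
\bibitem[CGH]{CGH} V. Colin, P. Ghiggini and K. Honda, Embedded contact homology and open book decompositions, arXiv:1008.2734.
\bibitem[CHR]{CHR} D. Cristofaro-Gardiner, M. Hutchings and V. G. B. Ramos, The asymptotics of ECH capacities, Invent. Math. 199 (2015), 187--214.
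\bibitem[Ed]{Ed} O. Edtmair, Disk-like surfaces of section and symplectic capacities, Geom. Funct. Anal. 34 (2024), 1399--1459.
\bibitem[Ek]{Ek} I. Ekeland, Convexity methods in Hamiltonian mechanics, Springer, 1990.
\bibitem[GHR]{GHR} J. Gutt, M. Hutchings and V. G. B. Ramos, Examples around the strong Viterbo conjecture, J. Fixed Point Theory Appl. 24 (2022), Paper No. 41.
\bibitem[HKO]{HKO} P. Haim-Kislev and Y. Ostrover, A counterexample to Viterbo's conjecture, arXiv:2405.16513.
\bibitem[HWZ]{HWZ} H. Hofer, K. Wysocki and E. Zehnder, The dynamics on three-dimensional strictly convex energy surfaces, Ann. of Math. 148 (1998), 197--289.
\bibitem[HrS]{HrS} U. L. Hryniewicz and P. A. S. Salom\~ao, Elliptic bindings for dynamically convex Reeb flows on the real projective three-space, Calc. Var. Partial Differential Equations 55 (2016), Art. 43.
\bibitem[H1]{H1} M. Hutchings, An index inequality for embedded pseudoholomorphic curves in symplectizations, J. Eur. Math. Soc. 4 (2002), 313--361.
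\bibitem[H2]{H2} M. Hutchings, The embedded contact homology index revisited, New perspectives and challenges in symplectic field theory, CRM Proc. Lecture Notes 49, Amer. Math. Soc., 2009, 263--297.
\bibitem[H3]{H3} M. Hutchings, Quantitative embedded contact homology, J. Differential Geom. 88 (2011), 231--266.
\bibitem[H4]{H4} M. Hutchings, Lecture notes on embedded contact homology, Contact and symplectic topology, Bolyai Soc. Math. Stud. 26, 2014, 389--484.
\bibitem[H5]{H5} M. Hutchings, Beyond ECH capacities, Geom. Topol. 20 (2016), 1085--1126.
\bibitem[HT]{HT} M. Hutchings and C. H. Taubes, Proof of the Arnold chord conjecture in three dimensions, II, Geom. Topol. 17 (2013), 2601--2688.
\bibitem[Lo]{Lo} Y. Long, Index theory for symplectic paths with applications, Progr. Math. 207, Birkh\"auser, 2002.
\bibitem[RS]{RS} C. A. Rogers and G. C. Shephard, The difference body of a convex body, Arch. Math. 8 (1957), 220--233.
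\bibitem[Sh]{Sh} T. Shibata, Dynamically convex and global surface of section in $L(p,p-1)$ from the viewpoint of ECH, arXiv:2306.04132.
\bibitem[Si1]{Si1} R. Siefring, Relative asymptotic behavior of pseudoholomorphic half-cylinders, Comm. Pure Appl. Math. 61 (2008), 1631--1684.
\bibitem[Si2]{Si2} R. Siefring, Intersection theory of punctured pseudoholomorphic curves, Geom. Topol. 15 (2011), 2351--2457.
\bibitem[V]{V} C. Viterbo, Metric and isoperimetric problems in symplectic geometry, J. Amer. Math. Soc. 13 (2000), 411--431.
\end{thebibliography}
\end{document}
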